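\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\gl}{\mathrm{gl}_1}

\title{Triangulations of non-bounding manifolds need many vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

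\begin{document}
\maketitle

\begin{abstract}
We prove that every triangulation of a closed smooth $n$-manifold that is not a boundary, for instance one of odd Euler characteristic, has at least $\exp(n^{1/2-o(1)})$ vertices. The exponent $1/2$ is optimal. This extends to all such manifolds, up to a polylogarithmic factor in the exponent, a bound of Frick, Hosseini, Myzelev, Narnapatti and Vasileuski for real projective spaces.
\end{abstract}

\section{Introduction and main results}

The topology of a manifold limits how economically it can be triangulated, and it is an old problem to find out which invariants force a triangulation to have many vertices. Brehm and K\"uhnel \cite{BK87} showed that a closed combinatorial $n$-manifold other than a sphere has at least $\frac{3n}{2}+3$ vertices, and that equality requires $n\in\{2,4,8,16\}$. Equality does occur in these four dimensions, for manifolds of Euler characteristic $3$ \cite{KB,BK92,Gai}. Triangulations of linear size also exist for other manifolds: Klee and Novik \cite{KN} triangulated every $n$-dimensional product of two spheres with $2n+4$ vertices. These products, however, are boundaries, and their Euler characteristic is even.

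In this article we ask how many vertices are needed for a closed smooth manifold that is \emph{non-bounding}, i.e., not the boundary of a compact manifold. By Thom's theorem \cite{Thom}, a manifold is non-bounding exactly when one of its Stiefel--Whitney numbers is nonzero. The question is therefore an instance of a problem raised by Swartz \cite[Section 1]{Sw}, who listed the cohomology ring, torsion and characteristic classes as invariants whose effect on triangulations was not understood.

Much more is now known about the cohomology ring. Nonzero cup products give polynomial lower bounds \cite{AM,GMP}. For $\R P^n$, Adiprasito, Avvakumov and Karasev \cite{AAK} found triangulations of subexponential size, and the order of magnitude of the exponent was recently determined by Frick, Hosseini, Myzelev, Narnapatti and Vasileuski. Recall that a \emph{$d$-type} is a space whose homotopy groups vanish above degree $d$.

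\begin{theorem}[{\cite[Sections 1.1 and 1.2]{FHMNV}}]\label{thm: known}
Let $n,d\geq 1$.
\begin{itemize}
\item[i.] The least number of vertices in a triangulation of $\R P^n$ lies between $\frac12\exp(\sqrt n/2)$ and $2^{10\sqrt{n+1}}$.
\item[ii.] There is a constant $C_d=2^{O(d^2)}$ such that every map from a simplicial complex with $N\geq2$ vertices to a $d$-type factors, up to homotopy, through a CW complex of dimension at most $C_d\log^2N$.
\end{itemize}
\end{theorem}

Part ii gives superpolynomial bounds for manifolds whose fundamental class is detected by a Postnikov stage of bounded degree, such as Grassmannians and symplectic manifolds. To our knowledge, no superpolynomial bound was known for non-bounding manifolds in general. Our main result is that none of them can do much better than projective space.

\begin{theorem}\label{thm: main}
There are absolute constants $c,C>0$ with the following properties. For $n\geq2$, every simplicial complex homotopy equivalent to a non-bounding closed smooth $n$-manifold has at least
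\[
\exp\left(\frac{c\sqrt n}{(\log n)^{11/2}}\right)
\]
vertices. For every $n\geq4$, some non-bounding closed smooth $n$-manifold has a triangulation with at most $\exp(C\sqrt n)$ vertices.
\end{theorem}

Hence the least number of vertices of a non-bounding smooth $n$-manifold is $\exp(n^{1/2+o(1)})$. In particular, in high dimensions a smooth manifold triangulated with polynomially many vertices is a boundary and has even Euler characteristic. The upper bound is a quick consequence of Theorem \ref{thm: known} i. The lower bound comes from a vanishing theorem for arbitrary vector bundles.

\begin{theorem}\label{thm: bundles}
Let $\Delta$ be a simplicial complex with $N\geq2$ vertices, let $B$ be one of $BO$, $BSO$ and $BU$, and let $\xi:|\Delta|\to B$ be any map. Let $q=p^e$ be a prime power, $n\geq1$ and $\ell=\lceil\log_2(n+1)\rceil$. If
\begin{equation}\label{eq: threshold}
n>64\,(17pe\ell)^{11}\log^2N,
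\end{equation}
then $\xi^*:H^n(B;\Z/q)\to H^n(|\Delta|;\Z/q)$ is zero.
\end{theorem}

Thus on a complex with $N$ vertices all Stiefel--Whitney classes of all vector bundles vanish above degree $(\log N)^{2+o(1)}$. The tautological bundles over $\R P^n$ and their multiples show that the exponent $2$ is optimal. Other coefficients give divisibility statements.

\begin{corollary}\label{cor: divisibility}
Let $M$ be a closed oriented smooth $n$-manifold that is homotopy equivalent to a simplicial complex with $N$ vertices, and suppose that \eqref{eq: threshold} holds. Then every Pontryagin number of $M$ is divisible by $q$, and so is every Chern number of every stable complex structure on $M$. If $p=2$ and $4\mid n$, then the signature of $M$ is divisible by $q$.
\end{corollary}

The proof of Theorem \ref{thm: bundles} has two parts. We show that a characteristic class of degree $n$ with coefficients in $\Z/q$ is pulled back from a $d$-type with $d=O(pe\log n)$. This order of $d$ in $n$ cannot be lowered (Example \ref{ex: stunted}), and at this order the constant $2^{O(d^2)}$ in Theorem \ref{thm: known} ii exceeds $n$, so that theorem gives no information. We therefore also prove a version of it whose constant is polynomial in $d$.

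Several ingredients come from earlier work. The Morse function built from entropy and a logarithmic barrier is the method of \cite{FHMNV}. The random choices in Section \ref{sec: blocks} are in the spirit of Gromov's random cones \cite{Gro}. The logarithmic relation between the degree of a characteristic class and the connective covers of $BO$ goes back to Stong \cite{Sto}, and Kuhn \cite{Kuhn} related it to the Adams filtration for general infinite loop spaces.

A word on scope. All triangulations in this article are simplicial complexes, and they need not be PL or compatible with the smooth structure. The manifold itself, however, must be smooth up to homotopy. We prove nothing about the remaining triangulable manifolds, and we leave a polylogarithmic gap in the exponent; see Section \ref{sec: open}.

\section{Definitions}

Simplicial complexes are finite, and $\log$ is the natural logarithm. For a complex $\Delta$ with vertex set $V$, let $\Pi$ be the simplex of probability measures on $V$ and let $\Pi^\circ$ be its interior. We take as geometric realization
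\[
|\Delta|=\{\mu\in\Pi:\ \supp\mu\in\Delta\},
\]
and we write $|\sigma|$ for the closed simplex of a face $\sigma$. We use three standard facts.

\begin{lemma}\label{lem: nerve}
Let $\mathcal S$ be a nonempty family of faces of $\Delta$ such that any $d+2$ of them, not necessarily distinct, share a vertex. Then $\bigcup_{\sigma\in\mathcal S}|\sigma|$ is $d$-connected.
\end{lemma}

Indeed, by the nerve theorem \cite[Theorem 10.6]{Bjo} the union is homotopy equivalent to a complex that has the same $(d+1)$-skeleton as a simplex.

\begin{lemma}[{\cite[Corollary 3.2 and Theorem 6.2]{BLM}}]\label{lem: differences}
Let $D$ be a function of $s$ independent random variables that changes by at most $1$ when one variable is changed. Then $\Var D\leq s/4$, and $\Pr[D\geq\Ex D+h]\leq\exp(-2h^2/s)$ for every $h>0$.
\end{lemma}

\begin{lemma}[{\cite[Section 3]{Mil}}]\label{lem: morse}
Let $G$ be a Morse function with compact sublevel sets on a manifold without boundary, and let $a'$ be a regular value. Then $\{G\leq a'\}$ is homotopy equivalent to a finite CW complex whose dimension is at most the largest index of a critical point of $G$.
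\end{lemma}

In Section \ref{sec: truncation} we work with spectra. We write $\tau_{\geq m}$ and $\tau_{\leq m}$ for connective covers and Postnikov truncations, $\tau_{[m,m']}$ for their composite, and $HA$ for an Eilenberg--Mac Lane spectrum. The connective real and complex K-theory spectra are $ko$ and $ku$, so that
\[
BO=\Omega^\infty\tau_{\geq1}ko,\qquad BSO=\Omega^\infty\tau_{\geq2}ko,\qquad BU=\Omega^\infty\tau_{\geq1}ku .
\]

\begin{lemma}[\cite{Ad61,Sto}]\label{lem: generators}
Let $k$ be $ko$ or $ku$, and let $p$ be a prime. Then $H^*(k;\F_p)$ is generated as a module over the Steenrod algebra by classes of degree less than $8p$.
\end{lemma}

More precisely, $H^*(ko;\F_2)$ is generated in degree $0$, and $H^*(ku;\F_p)$ is generated in degrees $0,2,\dots,2p-4$. For odd $p$, the spectrum $ko$ is $p$-locally a retract of $ku$.

An $E_\infty$-ring spectrum $R$ has a connective \emph{spectrum of units} $\gl R$. The space $\Omega^\infty\gl R$ is the union of the invertible components of $\Omega^\infty R$.

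\begin{lemma}[\cite{ABGHR}]\label{lem: units}
The functor $E\mapsto\Sigma^\infty_+\Omega^\infty E$ from connective spectra to $E_\infty$-ring spectra is left adjoint to $\gl$. If $u:E\to\gl R$ corresponds to a ring map $\Sigma^\infty_+\Omega^\infty E\to R$, then the composite of $\Omega^\infty u$ with the inclusion into $\Omega^\infty R$ is adjoint to the underlying map of spectra.
\end{lemma}

The next notion measures how far a random sample of vertices is from being a face.

\begin{definition}\label{def: defect}
Let $x=(x_1,\dots,x_s)\in V^s$. A face $\sigma$ \emph{misses} the position $i$ if $x_i\notin\sigma$. The \emph{defect} $D(x)$ is the least number of positions missed by a face of $\Delta$. The \emph{mean defect} of $\mu\in\Pi$ is
\[
F(\mu)=\Ex\,D(X_1,\dots,X_s),
\]
where the $X_i$ are independent with law $\mu$.
\end{definition}

The function $F$ is a polynomial. It is nonnegative on $\Pi$ and vanishes on $|\Delta|$. Changing one entry of $x$ changes $D(x)$ by at most $1$, so Lemma \ref{lem: differences} applies.

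\begin{example}
If $\Delta$ consists of two isolated vertices, then $D(x)$ is the number of occurrences of the rarer vertex in $x$. For large $s$, the function $F/s$ is uniformly close to $\min(\mu(1),\mu(2))$.
\end{example}

\section{From a complex with few vertices to a complex of small dimension}\label{sec: small}

Fix a complex $\Delta$ with $N\geq2$ vertices and an integer $d\geq1$. The goal of this section is the following statement.

\begin{theorem}\label{thm: factor}
Every map from $|\Delta|$ to a $d$-type factors, up to homotopy, through a CW complex of dimension at most $64(d+2)^{11}\log^2N$.
\end{theorem}

Throughout the section we put
\[
r=d+2,\qquad t=2r^6,\qquad s=rt,\qquad a=\frac{t}{4r}=\frac{r^5}{2}.
\]
We let $F$ be the mean defect for samples of length $s$, and we define
\[
Y=\{\mu\in\Pi:\ F(\mu)\leq a\}\supseteq|\Delta| .
\]
The argument has two steps. First we deform $|\Delta|$ inside $Y$ into a space of small homotopy dimension, see Proposition \ref{prop: morse}. Then we show that maps from $|\Delta|$ to $d$-types extend to $Y$, see Proposition \ref{prop: extend}.

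\subsection{A Morse function on the simplex}
For $\mu\in\Pi^\circ$, we write tangent vectors at $\mu$ as products $\mu\varphi$, where $\varphi:V\to\R$ has $\mu$-mean zero. For a smooth function $G$ on $\Pi^\circ$, let $G''(\varphi)$ be the second derivative of $z\mapsto G(\mu(1+z\varphi))$ at $z=0$.

\begin{lemma}\label{lem: hessian}
Let $\mu\in\Pi^\circ$ and $\varepsilon>0$. Suppose that $\varphi_1,\dots,\varphi_m$ have mean zero, are orthonormal in $L^2(\mu)$, and satisfy $F''(\varphi_h)<-\varepsilon$ for every $h$. Then $m\leq s^3/(2\varepsilon^2)$.
\end{lemma}

\begin{proof}
Let $X=(X_1,\dots,X_s)$ have independent entries with law $\mu$. Since
\[
F(\mu(1+z\varphi))=\Ex\Big[D(X)\prod_{i=1}^s(1+z\varphi(X_i))\Big],
\]
we have $F''(\varphi)=\Ex\big[D(X)\sum_{i\neq j}\varphi(X_i)\varphi(X_j)\big]$. Put
\[
\kappa(v,w)=\sum_{h=1}^m\varphi_h(v)\varphi_h(w),\qquad Z=2\sum_{i<j}\kappa(X_i,X_j).
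\]
Summing over $h$ gives $\Ex[D(X)Z]\leq-\varepsilon m$.

The kernel $\kappa$ has mean zero in each variable separately, and $\Ex\,\kappa(X_1,X_2)^2=m$. Hence the summands of $Z$ have mean zero and are pairwise orthogonal, so $\Ex Z=0$ and $\Ex Z^2=2s(s-1)m$. By the Cauchy--Schwarz inequality and Lemma \ref{lem: differences},
\[
(\varepsilon m)^2\leq\Var D(X)\cdot\Ex Z^2\leq\frac s4\cdot2s^2m . \qedhere
\]
\end{proof}

\begin{proposition}\label{prop: morse}
There is a subspace $W\subseteq Y$, homotopy equivalent to a CW complex of dimension at most $64r^{11}\log^2N$, such that the inclusion $|\Delta|\to Y$ is homotopic to a map with image in $W$.
\end{proposition}

\begin{proof}
Let $\upsilon$ be the uniform measure on $V$. By compactness there is $\gamma\in(0,1)$ such that $F((1-z)\mu+z\upsilon)\leq a/8$ for all $\mu\in|\Delta|$ and $z\in[0,\gamma]$. The map $\iota(\mu)=(1-\gamma)\mu+\gamma\upsilon$ takes $|\Delta|$ into $\Pi^\circ$, and it is homotopic in $Y$ to the inclusion.

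On $\Pi^\circ$ consider the functions
\[
\Ent(\mu)=\log N+\sum_{v\in V}\mu(v)\log\mu(v),\qquad A(\mu)=-\sum_{v\in V}\log\mu(v).
\]
The first takes values in $[0,\log N]$ and satisfies $\Ent''(\varphi)=\|\varphi\|^2_{L^2(\mu)}$. The second is positive and convex, and it tends to infinity at the boundary of $\Pi$.

Put $\varepsilon=a/(2\log N)$, and choose $\theta>0$ such that $\theta A\leq a/8$ on $\iota(|\Delta|)$. By Sard's theorem there is an affine function $\lambda:\Pi\to[0,a/8]$ for which
\[
G=F+\varepsilon\Ent+\theta A+\lambda
\]
is a Morse function on $\Pi^\circ$. The sublevel sets of $G$ are compact, $G\geq F$ everywhere, and $G\leq7a/8$ on $\iota(|\Delta|)$. Choose a regular value $a'\in(7a/8,a)$ and let $W=\{G\leq a'\}$. Then $\iota(|\Delta|)\subseteq W\subseteq Y$.

Let $\mu$ be a critical point of index $m$. Take an $L^2(\mu)$-orthonormal basis $\varphi_1,\dots,\varphi_m$ of a subspace on which $G''$ is negative definite. Then $F''(\varphi_h)+\varepsilon\leq G''(\varphi_h)<0$ for every $h$. As $s=2r^7$ and $\varepsilon=r^5/(4\log N)$, Lemma \ref{lem: hessian} gives
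\[
m\leq\frac{s^3}{2\varepsilon^2}=64r^{11}\log^2N .
\]
The claim now follows from Lemma \ref{lem: morse}.
\end{proof}

\subsection{Choosing blocks}\label{sec: blocks}
A \emph{block} is an element of $V^t$, so a sample of length $s$ consists of $r$ blocks. A \emph{$\mu$-random block} has independent entries with law $\mu$. We say that a face \emph{captures} a block if it misses fewer than $t/r$ of its positions.

Let $\beta=(b_1,\dots,b_j)$ be a list of blocks, with $0\leq j\leq r$. Complete it with $r-j$ independent $\mu$-random blocks, and let $Q(\beta,\mu)$ be the probability that the resulting sample has defect at least $t/r$. Put
\[
\delta=\exp(-r^3),\qquad\Lambda=4r^r .
\]
Since $\log4+r\log r<r^2$, we have $\Lambda^r\delta<1$.

\begin{lemma}\label{lem: Q}
The function $Q$ has the following properties.
\begin{itemize}
\item[i.] If $F(\mu)\leq2a$, then $Q(\emptyset,\mu)\leq\delta$.
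\item[ii.] If $j<r$ and $b$ is a $\mu$-random block, then $\Ex\,Q((\beta,b),\mu)=Q(\beta,\mu)$.
\item[iii.] If $Q(\beta,\mu)<1$, then some face captures all the blocks of $\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
For i, note that $2a=t/(2r)$. Lemma \ref{lem: differences} with $h=t/(2r)$ gives the bound $\exp(-t/(2r^3))=\delta$. Part ii is immediate from the definition. For iii, some completion of $\beta$ has defect less than $t/r$, so one face misses fewer than $t/r$ positions in all the blocks together.
\end{proof}

Part i is the reason for allowing a face to miss some positions. The failure probability is exponentially small in $r^3$, although the sample has only polynomial length.

There are finitely many lists $\beta$, and each $Q(\beta,\cdot)$ is continuous. We may therefore fix an iterated barycentric subdivision of $\Pi$ such that, on each of its simplices, $F$ varies by at most $a$ and every $Q(\beta,\cdot)$ varies by at most $\delta$. Let $T$ be the subcomplex generated by the simplices that meet $Y$. Then $Y\subseteq|T|$ and $F\leq2a$ on $|T|$. Moreover, a subcomplex of $T$ subdivides $|\Delta|$.

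Let $T_0$ be the $(d+1)$-skeleton of $T$, and write $\mu_\rho$ for the barycenter of a simplex $\rho$. A \emph{chain} is a sequence $\mathbf c=(\rho_1\subsetneq\dots\subsetneq\rho_j)$ of nonempty simplices of $T_0$. Its length $j$ is at most $r$.

\begin{lemma}\label{lem: blocks}
One can assign to every nonempty simplex $\rho$ of $T_0$ a block $b_\rho$, with all entries in $\supp\mu_\rho$, such that for every nonempty chain $\mathbf c$ some face of $\Delta$ captures all the blocks $b_\rho$ with $\rho\in\mathbf c$.
\end{lemma}

\begin{proof}
Write $b_{\mathbf c}=(b_{\rho_1},\dots,b_{\rho_j})$. We choose the blocks in order of increasing dimension, so that every nonempty chain satisfies
\begin{equation}\label{eq: invariant}
Q(b_{\mathbf c},\mu_{\rho_j})\leq\Lambda^j\delta .
\end{equation}
This suffices by Lemma \ref{lem: Q} iii, because $\Lambda^r\delta<1$.

Suppose that the blocks of the proper faces of $\rho$ have been chosen. Let $\mathbf c$ be a possibly empty chain of proper faces of $\rho$, of length $j\leq r-1$. We claim that
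\[
Q(b_{\mathbf c},\mu_\rho)\leq2\Lambda^j\delta .
\]
For $j=0$ this follows from Lemma \ref{lem: Q} i. For $j\geq1$ it follows from \eqref{eq: invariant}, since $\mu_{\rho_j}$ and $\mu_\rho$ lie in the same simplex.

Now let $b$ be a $\mu_\rho$-random block. By Lemma \ref{lem: Q} ii and Markov's inequality,
\[
\Pr\big[Q((b_{\mathbf c},b),\mu_\rho)>\Lambda^{j+1}\delta\big]\leq2/\Lambda .
\]
The chain $\mathbf c$ is determined by the function that sends a vertex of $\rho$ to the least $i$ for which $\rho_i$ contains it, or to $j+1$ if there is no such $i$. So there are at most $r^r$ such chains. With probability at least $1-2r^r/\Lambda=1/2$, the choice $b_\rho=b$ thus satisfies \eqref{eq: invariant} for all chains ending in $\rho$. Any outcome of positive probability has its entries in $\supp\mu_\rho$.
\end{proof}

\subsection{From blocks to an extension}

\begin{proposition}\label{prop: extend}
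Every map $f$ from $|\Delta|$ to a $d$-type $P$ extends to $Y$.
\end{proposition}

\begin{proof}
Fix blocks as in Lemma \ref{lem: blocks}. For a nonempty chain $\mathbf c$, let $\mathcal S(\mathbf c)$ be the nonempty family of faces of $\Delta$ that capture every block of $\mathbf c$, and put
\[
K(\mathbf c)=\bigcup_{\sigma\in\mathcal S(\mathbf c)}|\sigma|\subseteq|\Delta| .
\]
Any $r=d+2$ members of $\mathcal S(\mathbf c)$ together miss fewer than $t$ positions of a fixed block of $\mathbf c$, so they share a vertex. By Lemma \ref{lem: nerve}, $K(\mathbf c)$ is $d$-connected. Also, $\mathbf c\subseteq\mathbf c'$ implies $K(\mathbf c')\subseteq K(\mathbf c)$.

A simplex of the second barycentric subdivision of $T_0$ is a flag $\omega=(\mathbf c_0\subsetneq\dots\subsetneq\mathbf c_m)$ of nonempty chains. Define $K(\omega)=K(\mathbf c_0)$. If $\omega'$ is a face of $\omega$, then the least chain of $\omega'$ contains $\mathbf c_0$, and so $K(\omega')\subseteq K(\omega)$.

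We claim that $\omega\subseteq K(\omega)$ whenever $\omega$ lies in $|\Delta|$. Let $\rho$ be the largest simplex of $\mathbf c_m$. The relative interior of $\omega$ lies in that of $\rho$. Hence $\rho$ lies in $|\Delta|$, and $\sigma=\supp\mu_\rho$ is a face of $\Delta$ with $\omega\subseteq\rho\subseteq|\sigma|$. For every face $\rho'$ of $\rho$, the entries of $b_{\rho'}$ lie in $\supp\mu_{\rho'}\subseteq\sigma$. Therefore $\sigma\in\mathcal S(\mathbf c_0)$, which proves the claim.

We now build $g:|T_0|\to|\Delta|$ with $g(\omega)\subseteq K(\omega)$ for every $\omega$. On $|T_0|\cap|\Delta|$ we take the identity, as the claim allows. We extend it over the other simplices in order of increasing dimension. This is possible because $\dim\omega\leq d+1$ and $K(\omega)$ is $d$-connected.

The maps $f\circ g$ and $f$ glue to a map $|T_0|\cup|\Delta|\to P$. The remaining simplices of $T$ have dimension at least $d+2$, and the homotopy groups of $P$ vanish in degrees at least $d+1$. So the map extends to $|T|$, which contains $Y$.
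\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: factor}]
Extend the given map to $Y$ by Proposition \ref{prop: extend}. By Proposition \ref{prop: morse}, its restriction to $|\Delta|$ factors up to homotopy through $W$.
\end{proof}

\section{The truncation step}\label{sec: truncation}

In this section we show that characteristic classes of degree $n$ are already defined on a Postnikov stage of degree $O(pe\log n)$, and then we prove the main results. Fix $n$, $q=p^e$, $\ell$ and $B$ as in Theorem \ref{thm: bundles}. Write $B=\Omega^\infty E$, where $E$ is $\tau_{\geq1}ko$, $\tau_{\geq2}ko$ or $\tau_{\geq1}ku$. Let $k$ be $ko$ or $ku$ accordingly, and put
\[
E_j=\tau_{\geq8pj}E=\tau_{\geq8pj}k\qquad(j\geq1).
\]

\begin{lemma}\label{lem: zero}
For every $j\geq1$, the map $E_{j+1}\to E_j$ is zero in mod $p$ cohomology.
\end{lemma}

\begin{proof}
By Bott periodicity $E_j\simeq\Sigma^{8pj}k$. By Lemma \ref{lem: generators}, its cohomology is generated over the Steenrod algebra in degrees less than $8p(j+1)$. The spectrum $E_{j+1}$ has no cohomology in those degrees.
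\end{proof}

Since $B$ is an infinite loop space, $H\Z/q\wedge\Sigma^\infty_+B$ is a connective $E_\infty$-algebra over $H\Z/q$. Its truncation
\[
R=\tau_{\leq n}\big(H\Z/q\wedge\Sigma^\infty_+B\big)
\]
is again such an algebra, and the truncation map is a map of algebras \cite[Section 7.1.3]{Lur}. The groups $\pi_iR=H_i(B;\Z/q)$, $0\leq i\leq n$, are finite and annihilated by $q$. Let $U=\tau_{\geq1}\gl R$.

\begin{lemma}\label{lem: tower}
There is a sequence of spectra $0=U_{e\ell}\to\dots\to U_1\to U_0=U$ in which each cofiber $U_m/U_{m+1}$ is a finite product of shifts of $H\F_p$.
\end{lemma}

\begin{proof}
We first recall that
\begin{equation}\label{eq: log}
\tau_{[m,2m-1]}\,\gl R\simeq\tau_{[m,2m-1]}\,R\qquad\text{for every }m\geq1,
\end{equation}
see \cite[Section 5]{MS16}. Here is the argument. Let $J$ be a spectrum with no homotopy below degree $m$. For $i\leq2m-1$, the Freudenthal suspension theorem shows that the first map in
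\[
\pi_i(\Omega^\infty J)\to\pi_i(\Sigma^\infty\Omega^\infty J)\to\pi_i(J)
\]
is onto. The composite is an isomorphism, hence so is the second map. Thus $\tau_{\leq2m-1}J$ depends only on the pointed space $\Omega^\infty J$. For $J=\tau_{\geq m}\gl R$ and $J=\tau_{\geq m}R$, these spaces are the $(m-1)$-connected covers of the components of $1$ and of $0$ in $\Omega^\infty R$. They are equivalent by translation, and \eqref{eq: log} follows.

The homotopy of $U$ lies in degrees $1,\dots,n$, and $n\leq2^\ell-1$. So the covers $\tau_{\geq2^i}U$, $0\leq i\leq\ell$, filter $U$ with the $\ell$ layers $\tau_{[2^i,2^{i+1}-1]}U$. By \eqref{eq: log}, each layer is equivalent to an $H\Z$-module. It is therefore a finite product of spectra $\Sigma^jH(\pi_jR)$.

Filter each group $\pi_jR$ by the subgroups $p^h\pi_jR$, $0\leq h\leq e$. This divides each layer into $e$ steps whose cofibers are finite products of shifts of $H\F_p$. Pulling these steps back along the map from $\tau_{\geq2^i}U$ to its layer gives the required sequence.
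\end{proof}

\begin{proposition}\label{prop: descend}
Let $d=8p(e\ell+1)-1$. Every class $\alpha\in H^n(B;\Z/q)$ is pulled back along the map from $B$ to the $d$-type $P=\Omega^\infty\tau_{\leq d}E$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem: units}, the ring map $\Sigma^\infty_+B\to R$ corresponds to a map of spectra $u:E\to\gl R$. Let $\eta:B\to\Omega^\infty R$ be the induced map of spaces.

The class $\alpha$ is a map $\Sigma^\infty_+B\to\Sigma^nH\Z/q$. It extends to $H\Z/q\wedge\Sigma^\infty_+B$ by the multiplication of $H\Z/q$. This extension factors through $R$, because the target has no homotopy above degree $n$. Hence $\alpha$ is represented by a composite
\[
B\xrightarrow{\ \eta\ }\Omega^\infty R\longrightarrow K(\Z/q,n).
\]
It is thus enough to show that $u$ factors through $\tau_{\leq d}E$.

We prove by induction on $m$ that, for $0\leq m\leq e\ell$, the restriction of $u$ to $E_{m+1}$ lifts to the spectrum $U_m$ of Lemma \ref{lem: tower}. For $m=0$ this holds because $E_1$ has no homotopy below degree $1$. Suppose that $m<e\ell$ and that a lift $E_{m+1}\to U_m$ is given. Its composite with $U_m\to U_m/U_{m+1}$ is a finite list of mod $p$ cohomology classes of $E_{m+1}$. These classes vanish on $E_{m+2}$ by Lemma \ref{lem: zero}. So the restriction to $E_{m+2}$ lifts to $U_{m+1}$.

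Since $U_{e\ell}=0$, the map $u$ is null on $E_{e\ell+1}=\tau_{\geq d+1}E$. It therefore factors through the cofiber $\tau_{\leq d}E$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm: bundles}]
Let $d$ and $P$ be as in Proposition \ref{prop: descend}, and note that $d+2\leq16pe\ell+1\leq17pe\ell$. By Theorem \ref{thm: factor} and \eqref{eq: threshold}, the composite $|\Delta|\to B\to P$ factors up to homotopy through a CW complex of dimension less than $n$. So it is zero on $H^n(P;\Z/q)$. By Proposition \ref{prop: descend}, every class of $H^n(B;\Z/q)$ comes from $H^n(P;\Z/q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $M$ be a non-bounding closed smooth $n$-manifold, and let $\Delta$ be a complex with $N$ vertices that is homotopy equivalent to $M$. Clearly $N\geq2$. By \cite{Thom}, some class of $H^n(BO;\F_2)$ is nonzero on the tangent bundle of $M$, and hence on its pullback to $|\Delta|$. Theorem \ref{thm: bundles} with $q=2$ gives
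\[
\log N\geq\frac{\sqrt n}{8\,\big(34\lceil\log_2(n+1)\rceil\big)^{11/2}},
\]
which is the lower bound.

For the upper bound with $n$ even, take $\R P^n$. It has odd Euler characteristic, and Theorem \ref{thm: known} i provides the triangulation. For odd $n\geq5$, take $\R P^{n-5}\times M_5$, where $M_5$ is a fixed non-bounding $5$-manifold, such as $SU(3)/SO(3)$. The product is non-bounding because the unoriented cobordism ring is a polynomial ring over $\F_2$ \cite{Thom}. Finally, a product of two simplicial complexes can be triangulated on the product of their vertex sets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: divisibility}]
The first two statements are Theorem \ref{thm: bundles} for $BSO$ and $BU$. By Hirzebruch's theorem \cite[Section 19]{MS74}, the signature is the characteristic number of the multiplicative sequence of $x/\tanh x$. For $i\geq1$, the coefficient of $x^{2i}$ in this series is $2^{2i}B_{2i}/(2i)!$. The Bernoulli number $B_{2i}$ has $2$-adic valuation $-1$, and $(2i)!$ has valuation at most $2i-1$. So all the coefficients have odd denominators. The signature is thus a combination of Pontryagin numbers whose coefficients have odd denominators, and the last statement follows from the first.
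\end{proof}

\begin{example}\label{ex: stunted}
Let $n=2^j$ with $j\geq1$, and let $L$ be the tautological line bundle over $\R P^n$. The group $\widetilde{KO}(\R P^j)$ has order dividing $2^j$ \cite{Ad62}. So the stable class of $nL$ is pulled back from the $j$-connected space $\R P^n/\R P^j$. Since $w_n(nL)\neq0$, this space carries a bundle with $w_n\neq0$.

Every map from $\R P^n/\R P^j$ to a $j$-type is null-homotopic. Hence $w_n$ is not pulled back from any $j$-type, and the order $\log n$ in Proposition \ref{prop: descend} is optimal. By Theorem \ref{thm: bundles}, every complex homotopy equivalent to $\R P^n/\R P^j$ has at least $\exp(n^{1/2-o(1)})$ vertices.
\end{example}

\begin{remark}
Finite coefficients are essential, and so is some dependence on $p$ in \eqref{eq: threshold}. The sphere $\mathbb S^{2m}$ has a triangulation with $2m+2$ vertices. It carries a complex bundle whose $m$-th Chern class is $(m-1)!$ times a generator, and this class is nonzero modulo every prime $p\geq m$.
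\end{remark}

\begin{remark}
Corollary \ref{cor: divisibility} gives a combinatorial obstruction to smoothing. Suppose that a closed oriented $n$-manifold, with $4\mid n$, has a triangulation with at most $n^A$ vertices for a fixed $A$. If it is homotopy equivalent to a closed smooth manifold, then its signature is divisible by $2^e$ for all $e\leq c_A\,n^{1/11}/(\log n)^{13/11}$, where $c_A>0$ depends only on $A$.
\end{remark}

\section{Open problems}\label{sec: open}

We end with the two points that our argument leaves open. The first is the role of smoothness. Lemma \ref{lem: zero} rests on Bott periodicity, and we have no substitute for it for PL bundles or spherical fibrations.

\begin{question}
Does every triangulated closed $n$-manifold of odd Euler characteristic, smoothable or not, have a number of vertices that is superpolynomial in $n$?
\end{question}

The second is the logarithmic factor in Theorem \ref{thm: main}. We have not tried to optimize the exponent $11/2$. Example \ref{ex: stunted} shows that Postnikov stages of unbounded degree are needed in our approach, so some loss may be unavoidable.

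\begin{question}
Are there non-bounding closed smooth $n$-manifolds, for infinitely many $n$, that have triangulations with $\exp(o(\sqrt n))$ vertices?
\end{question}

The same issue arises for a single characteristic class.

\begin{problem}
Determine, up to a constant factor, the largest $n$ such that some vector bundle over some complex with $N$ vertices has $w_n\neq0$. It lies between a constant multiple of $\log^2N$ and a constant multiple of $\log^2N\,(\log\log N)^{11}$.
\end{problem}

\end{document}
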